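\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\capa}{cap}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{H\"older continuity for quasilinear elliptic equations with
generalized Orlicz growth: from one equation to all}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if one variational equation satisfies De\,Giorgi's oscillation
estimate, then the bounded solutions of every equation with the same growth and
measurable coefficients are H\"older continuous. The admissible growth functions
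include variable exponents with an arbitrary modulus of continuity, and weights
$w$ for which $w$ and $w^{-1/(p-1)}$ are merely integrable. No doubling condition
and no Harnack, Poincar\'e or Sobolev inequality is assumed. The proof passes
through a capacity condition which is necessary for the oscillation estimate and
sufficient for H\"older continuity.

\textbf{Keywords:} generalized Orlicz growth, variable exponent, capacity,
H\"older continuity, stability, Liouville theorem.

\textbf{MSC (2020):} 35B65, 35J62, 35J70, 31C45, 35B53.
\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\mathbb{R}^{n}$, $n\geqslant2$, be a bounded domain. We study
the equations
\begin{equation}\label{eq}
{\rm div}\,\mathcal{A}(x,u,\nabla u)=0,\quad x\in\Omega,
\end{equation}
where $\mathcal{A}$ is a Carath\'eodory vector field such that, for some
$\Lambda\geqslant1$,
\begin{equation}\label{structure}
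\mathcal{A}(x,u,\xi)\cdot\xi\geqslant G(x,|\xi|),\qquad
|\mathcal{A}(x,u,\xi)|\leqslant\Lambda\,g(x,|\xi|),\qquad G(x,t):=g(x,t)\,t.
\end{equation}
The model case is
\begin{equation}\label{model}
{\rm div}\Big(g(x,|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big)=0.
\end{equation}
Our standing hypotheses on $g:\Omega\times[0,\infty)\to[0,\infty)$ are the
following.
\begin{itemize}
\item[(${\rm g}$)] The function $g$ is measurable in $x$, continuous in $t$, and
positive for $t>0$.
\item[(${\rm g}_1$)] There are $1<p\leqslant q$ and $c_1\geqslant1$ such that
$$
\tau^{p-1}\leqslant\frac{g(x,\tau t)}{g(x,t)}\leqslant c_1\tau^{q-1}
\quad\text{for } x\in\Omega,\ t>0,\ \tau\geqslant1.
$$
\item[(${\rm g}_2$)] $W(\Omega)<\infty$, where $w:=g(\cdot,1)$ and
$W(U):=\int_U\big(1+w+w^{-1/(p-1)}\big)\,dx$.
\item[(${\rm g}_3$)] There is $c_2\geqslant1$ with the following property. For
each $\varepsilon>0$ there are $r_\varepsilon>0$ and $b_\varepsilon\geqslant0$
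such that every ball $U\subset\Omega$ of radius at most $r_\varepsilon$ has an
exponent $p_U$ with
$$
c_2^{-1}\tau^{p_U}\leqslant\frac{G(x,\tau t)}{G(x,t)}\leqslant
c_2\,\tau^{p_U+\varepsilon}\quad\text{for } x\in U,\ t>b_\varepsilon,\ \tau\geqslant1.
$$
Unless all $b_\varepsilon$ are zero, we also require $w$ and $1/w$ to be bounded.
\end{itemize}
Condition (${\rm g}_3$) says that the order of growth depends continuously on
$x$. It prescribes no rate, and it does not compare the size of $g$ at different
points. The following functions are admissible:
$$
w(x)\,t^{p(x)-1},\qquad t^{p(x)-1}+t^{q(x)-1},\qquad
t^{p(x)-1}\big(1+b(x)\ln(1+t)\big).
$$
Here $1<p(\cdot)\leqslant q(\cdot)$ are any continuous functions on
$\overline{\Omega}$, $0\leqslant b\in L^\infty(\Omega)$, and $w$ is any weight
satisfying (${\rm g}_2$).

Under such weak hypotheses solutions can be discontinuous. Since the work of
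Zhikov \cite{Zh}, much effort has gone into finding conditions on the
$x$-dependence of $g$ which rule this out. The logarithmic condition and its
Orlicz analogue give Harnack's inequality and H\"older continuity \cite{Al,HHT}.
Alkhutov and Krasheninnikova \cite{AK} obtained continuity slightly beyond the
logarithmic condition. Shan, Skrypnik and Voitovych \cite{SSV} allowed
$g(\cdot,t/r)$ to vary by a factor $e^{\lambda(r)}$ on balls of radius $r$, and
proved Harnack's inequality for \eqref{model} with a constant of the form
$\exp(c\,e^{\beta\lambda(r)})$; see also \cite{SY}. Other approaches use
Muckenhoupt conditions \cite{FKS,ADKO,ABD} or, for linear equations, coarse
ellipticity \cite{AAKT,Ny}. A separate group of results concerns coefficients
which behave differently on the two sides of an interface \cite{AF,AZ,AH}. There
the solutions are H\"older continuous, although the classical Harnack inequality
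may fail.

Each of these conditions is sufficient, and each comes with its own proof. One
may ask whether it is enough to know that the model equation itself is regular.
For Harnack's inequality and linear symmetric operators this is the stability
problem, solved by Barlow and Murugan \cite{BM} after the work of Bass
\cite{Bass}; see also \cite{BCM}, and \cite{Ya} for $p$-energies with two-sided
capacity bounds. Those arguments start from Harnack's inequality and work with a
doubling measure. Weaker properties of solutions need not survive a bounded change
of the coefficients: the Liouville property does not \cite{Ly,Be}. We assume only
the decay of oscillation, for a single equation, and prove H\"older continuity for
the whole class \eqref{eq}, \eqref{structure}. To our knowledge this is new even
for linear equations.

To state the results we need three definitions. Put
$$
E(v;U):=\int_U G(x,|\nabla v|)\,dx .
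$$
As in \cite{SSV}, $W^{1,G}(U)$ consists of all $v\in W^{1,1}(U)$ with
$E(v;U)<\infty$, and $W^{1,G}_0(U)$ consists of its compactly supported elements.
For these we write simply $E(v)$. Density of smooth functions is not assumed.
The symbol $\osc$ denotes the essential oscillation. If $B$ is a ball, $LB$ is the
concentric ball whose radius is $L$ times larger.

\begin{definition}
A bounded weak solution of \eqref{eq} is a function
$u\in W^{1,G}_{\rm loc}(\Omega)\cap L^\infty(\Omega)$ such that
$\int_\Omega\mathcal{A}(x,u,\nabla u)\cdot\nabla\varphi\,dx=0$ for all
$\varphi\in W^{1,G}_0(\Omega)$.
\end{definition}

We fix $K\geqslant1$ and consider solutions with $\osc_\Omega u\leqslant K$.

\begin{definition}
Let $F(x,\xi)$ be measurable in $x$ and convex in $\xi$, with
$c_3^{-1}G(x,|\xi|)\leqslant F(x,\xi)\leqslant c_3G(x,|\xi|)$. We say that $F$
has \emph{property} (O) if there are $\theta\in(0,1)$, $\ell\geqslant1$ and
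$c_4\geqslant0$ such that
\begin{equation}\label{O}
\osc_{B_r}v\leqslant\theta\osc_{B_{\ell r}}v+c_4r
\end{equation}
whenever $B_{\ell r}\Subset\Omega$, $v\in W^{1,G}(B_{\ell r})$,
$0\leqslant v\leqslant K$, and $v$ minimizes $\int_{B_{\ell r}}F(x,\nabla v)\,dx$
in the class $v+W^{1,G}_0(B_{\ell r})$.
\end{definition}

For $F(x,\xi)=\int_0^{|\xi|}g(x,t)\,dt$ the minimizers solve \eqref{model}, and
\eqref{O} is De\,Giorgi's oscillation estimate for that equation. It follows from
Harnack's inequality with a constant independent of the ball, and also from any
scale-invariant H\"older estimate.

For a ball $B$ with $LB\subset\Omega$, a measurable set $X$ and $h>0$, let
$$
\capa_h(X;B):=\inf\big\{E(\varphi):\ \varphi\in W^{1,G}_0(LB),\
0\leqslant\varphi\leqslant h,\ \varphi=h\text{ a.e. on }X\cap B\big\}.
$$

\begin{definition}
We say that $g$ satisfies \emph{condition} (C) if there are $L\geqslant2$,
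$\kappa\geqslant1$ and $r_*\in(0,1]$ such that
\begin{equation}\label{C}
\min\big\{\capa_h(\{f=0\};B),\ \capa_h(\{f=h\};B)\big\}\leqslant\kappa\,E(f;LB)
\end{equation}
for every ball $B$ of radius $r\leqslant r_*$ with $LB\subset\Omega$, every
$h\in[r,K]$, and every $f\in W^{1,G}(LB)$ with $0\leqslant f\leqslant h$.
\end{definition}

Condition (C) forbids two parts of a ball to be well connected to the outside and
at the same time insulated from each other. That is what happens at the centre of
Zhikov's checkerboard.

By the \emph{data} we mean $n,p,q,c_1,c_2,\Lambda,K,L,\kappa$ and the number $m$
in the next theorem. The letter $\gamma$ stands for constants which depend only on
the data, not necessarily the same at each occurrence.

\begin{theorem}[H\"older estimate]\label{th1}
Assume {\rm(${\rm g}$)}, {\rm(${\rm g}_1$)--(${\rm g}_3$)} and {\rm(C)}, and let
$m\geqslant1$. There are $\alpha>0$ and $\rho_0>0$ such that every bounded weak
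solution of \eqref{eq}, \eqref{structure} with $\osc_\Omega u\leqslant K$ satisfies
\begin{equation}\label{holder}
\osc_{B_\rho(x_0)}u\leqslant10K\rho^{\alpha}
\end{equation}
whenever $\rho\leqslant\rho_0$, $W(\Omega)\leqslant\rho^{-m}$ and
$B_{\sqrt\rho}(x_0)\Subset\Omega$. In particular,
$u\in C^{0,\alpha}_{\rm loc}(\Omega)$. The exponent $\alpha$ depends only on the
data, and $\rho_0$ depends only on the data, $r_*$ and the quantities in
{\rm(${\rm g}_3$)}.
\end{theorem}

\begin{theorem}[necessity of the capacity condition]\label{th2}
Assume {\rm(${\rm g}$)}, {\rm(${\rm g}_1$)}, {\rm(${\rm g}_2$)}. If some
integrand $F$ has property {\rm(O)}, then $g$ satisfies {\rm(C)} with $L=2\ell$.
The numbers $\kappa$, $r_*$ depend only on $q,c_1,c_3,c_4,\theta$.
\end{theorem}

Together these two theorems give the main result.

\begin{theorem}[from one equation to all]\label{th3}
Assume {\rm(${\rm g}$)}, {\rm(${\rm g}_1$)--(${\rm g}_3$)}, and suppose that some
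integrand $F$, for instance that of \eqref{model}, has property {\rm(O)}. Then for
every $\Lambda$ there is $\alpha>0$ such that all bounded weak solutions with
$\osc_\Omega u\leqslant K$, of all equations \eqref{eq}, \eqref{structure}, belong
to $C^{0,\alpha}_{\rm loc}(\Omega)$.
\end{theorem}

\begin{corollary}[Liouville theorem]\label{cor}
Let $g(x,t)=w(x)t^{p-1}$ in $\mathbb{R}^n$, where $W(B_R(0))$ grows at most
polynomially in $R$. Suppose that bounded solutions of \eqref{model} satisfy
\eqref{O} with $c_4=0$ in all balls. Then for every $\Lambda$ there is
$\alpha_0>0$ such that each locally bounded entire solution of \eqref{eq},
\eqref{structure} with $u(x)=O(|x|^{\alpha_0})$ at infinity is constant.
\end{corollary}

These results have three limitations. Condition (${\rm g}_3$) excludes in general
the double phase function $t^{p-1}+a(x)t^{q-1}$ with $q>p$. Theorem~\ref{th3}
gives H\"older continuity, and we do not claim that \eqref{O} itself is inherited
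at every scale. Finally, (C) is proved to be necessary for (O), not for H\"older
continuity alone.

Theorem~\ref{th1} cannot be proved by the usual iteration. Without
(${\rm g}_2$), condition (C) does not even imply continuity (Remark~\ref{rem}),
and (${\rm g}_2$) is not scale invariant. We use a counting argument instead.
Condition (C) assigns to each ball a \emph{median} of $u$. If \eqref{holder}
fails, then (${\rm g}_2$) forces the energy of $u$ on certain level sets to decay
no faster than a power of the radius. From this we find one scale at which the
energy is doubling on many level sets simultaneously. At that scale a fixed finite
family of smaller balls must have more distinct medians than it has members.

Several tools are borrowed. We use Maz'ya's capacitary truncation \cite{Ma} and
Widman's hole filling \cite{Wi}. Cut-off functions adapted to the solution on a
well-chosen shell appear in \cite{BS,AAKT}. The idea of extracting doubling scales
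from a polynomial bound is familiar from \cite{CM,Kl}.

Theorem~\ref{th1} is proved in Section~\ref{s2}. Theorem~\ref{th2} and
Corollary~\ref{cor} are proved in Section~\ref{s3}.

\section{Proof of Theorem \ref{th1} (the H\"older estimate)}\label{s2}

We begin with some elementary inequalities. By (${\rm g}_1$), considering
separately $b\leqslant\varepsilon a$ and $b>\varepsilon a$, we have
\begin{equation}\label{young}
g(x,a)\,b\leqslant\varepsilon\,G(x,a)+c_1\varepsilon^{1-q}G(x,b),
\qquad a,b\geqslant0,\quad0<\varepsilon\leqslant1.
\end{equation}
Also $g(x,t)\geqslant w(x)\min\{t^{p-1},t^{q-1}/c_1\}$. Considering separately
$g(x,t)\geqslant\varepsilon$ and $g(x,t)<\varepsilon$, we get
\begin{equation}\label{linear}
t\leqslant\varepsilon^{-1}G(x,t)+\gamma\big(\varepsilon^{\frac1{p-1}}
+\varepsilon^{\frac1{q-1}}\big)\big(1+w(x)^{-\frac1{p-1}}\big),
\qquad t\geqslant0,\quad\varepsilon>0.
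\end{equation}
Since $E(\max_i\varphi_i)\leqslant\sum_iE(\varphi_i)$, the capacity is subadditive
in $X$. By (${\rm g}_1$),
\begin{equation}\label{scaling}
\tau^p\capa_h(X;B)\leqslant\capa_{\tau h}(X;B)\leqslant c_1\tau^q\capa_h(X;B),
\qquad\tau\geqslant1.
\end{equation}
Let $B$ have radius $r$, and let $\varphi$ be admissible for $\capa_r(X;B)$. The
unweighted Friedrichs inequality gives
$|X\cap B|\leqslant\gamma\int|\nabla\varphi|\,dx$. We apply \eqref{linear} with
$\varepsilon^{1/(q-1)}$ equal to a small multiple of $|X\cap B|/W(LB)$ and obtain
\begin{equation}\label{measure}
|X\cap B|^q\leqslant\gamma\,W(LB)^{q-1}\capa_r(X;B).
\end{equation}
To shorten the formulas we argue as if the infimum defining the capacity were
attained. Each estimate involves finitely many capacities, so one may take almost
optimal functions and let the errors tend to zero.

Fix $u$, $x_0$ and $\rho$ as in the theorem, write $B_r:=B_r(x_0)$, and set
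$$
D(k,r):=E\big(u;B_r\cap\{u>k\}\big).
$$
``For small $\rho$'' means for $\rho\leqslant\rho_0$, with $\rho_0$ as in the
theorem. We assume $\sqrt\rho\leqslant r_*$, and all capacities below are taken in
balls $B$ with $LB\subset B_{\sqrt\rho}$. The equation is used only through the
existence of a divergence-free field $\mathbf{a}$ with
$\mathbf{a}\cdot\nabla u\geqslant G(x,|\nabla u|)$ and
$|\mathbf{a}|\leqslant\Lambda g(x,|\nabla u|)$. Hence everything we prove for $u$
also holds for $\pm u+{\rm const}$.

Let $k\geqslant\essinf_\Omega u$, let $\varphi$ be admissible for
$\capa_K(\{u>k\};B_r)$, and put $\zeta=\varphi/K$. Testing the equation with
$(u-k)_+\zeta^q$ and using \eqref{young} with $\varepsilon=\zeta/(2q\Lambda)$, we
find
\begin{equation}\label{cacc}
D(k,r)\leqslant\gamma\capa_K(\{u>k\};B_r).
\end{equation}

Put $\kappa_1:=6c_2^2\kappa$. Let $B$ be a ball of radius $r$, and let
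$r\leqslant l-k\leqslant K$. We call the interval $(k,l)$
\begin{align*}
\text{\emph{high} in }B&\quad\text{if}\quad
\capa_{l-k}(\{u\geqslant l\};B)\leqslant\kappa_1E\big(u;LB\cap\{k<u<l\}\big),\\
\text{\emph{low} in }B&\quad\text{if}\quad
\capa_{l-k}(\{u\leqslant k\};B)\leqslant\kappa_1E\big(u;LB\cap\{k<u<l\}\big).
\end{align*}
Condition (C), applied to $f=\min\{(u-k)_+,l-k\}$, shows that at least one of
these two inequalities holds, even with $\kappa$ in place of $\kappa_1$.

By an \emph{$s$-ball} we mean an open ball of radius $s$ centred at a point of
$x_0+sn^{-1/2}\mathbb{Z}^n$. The $s$-balls cover $\mathbb{R}^n$, and their dilates
$LB$ overlap at most $\gamma$ times. If an $s$-ball $B$ meets the sphere
$\partial B_R$, then $LB\subset B_{R+2Ls}\setminus B_{R-2Ls}$.

The first three lemmas lead to a lower bound for the energy.

\begin{lemma}[cut-off]\label{lcut}
Suppose that the intervals $(k+2^i\delta,k+2^{i+1}\delta)$, $0\leqslant i\leqslant I$,
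are high in $B$. Then there is a nonnegative $\varphi_B\in W^{1,G}_0(LB)$ such that
$$
\varphi_B\geqslant\min\{(u-k-2\delta)_+,\,2^{I+2}\delta\}\ \text{ a.e. in }B,
\qquad E(\varphi_B)\leqslant\gamma\,E\big(u;LB\cap\{u>k\}\big).
$$
\end{lemma}

\begin{proof}
Let $\varphi_i$ be optimal for $\capa_{2^i\delta}(\{u\geqslant k+2^{i+1}\delta\};B)$,
and put $\varphi_B:=4\max_i\varphi_i$. Then $\varphi_B\geqslant2^{i+2}\delta$ on
$B\cap\{u\geqslant k+2^{i+1}\delta\}$, which gives the first inequality. The
second holds because the intervals are disjoint.
\end{proof}

\begin{lemma}[level sets of very small capacity]\label{lsup}
There is $N$, depending only on the data, such that for small $\rho$ and every
$k\in\mathbb{R}$,
$$
\capa_{2\rho}(\{u>k\};B_{2\rho})\leqslant\rho^N
\quad\Longrightarrow\quad u\leqslant k+\rho\ \text{ a.e. in }B_\rho .
$$
\end{lemma}

\begin{proof}
Put $N_0:=(n+m)q+1$, $s_j:=4^{-j}\rho^4$, $k_0:=k$, $R_0:=2\rho$, and
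$$
k_{j+1}:=k_j+3\sqrt{s_j},\qquad R_{j+1}:=R_j-6L\sqrt{s_j}.
$$
Since $\sum_j\sqrt{s_j}=2\rho^2$, for small $\rho$ we have $k_j\leqslant k+\rho$
and $R_j\geqslant\rho$. It is therefore enough to prove, for all $j$, that
\begin{equation}\label{induction}
|B_{R_j}\cap\{u>k_j\}|+D(k_j,R_j)\leqslant s_j^{N_0}.
\end{equation}
Let $j=0$. If $N$ is large, \eqref{measure} and $W(\Omega)\leqslant\rho^{-m}$
bound the first term by $s_0^{N_0}/2$. In particular $k\geqslant\essinf_\Omega u$.
By \eqref{cacc} and \eqref{scaling}, the second term is at most
$\gamma\rho^{N-q}\leqslant s_0^{N_0}/2$.

Assume \eqref{induction} for some $j$, and write $s=s_j$. Let $B$ be an $s$-ball
with $LB\subset B_{R_j}$. The set $\{u\leqslant k_j\}$ fills at least half of $B$,
so \eqref{measure} gives
$$
\capa_s(\{u\leqslant k_j\};B)\geqslant\gamma^{-1}s^{(n+m)q}>\kappa_1D(k_j,R_j).
$$
Thus no interval contained in $(k_j,\infty)$, with length in $[s,K]$, is low in
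$B$. Hence all such intervals are high.

Take $l\geqslant k_j$ and $\rho\leqslant R\leqslant R_j-2Ls$. To each $s$-ball
meeting $\partial B_R$ apply Lemma~\ref{lcut} at the level $l$, with $\delta=s$ and
the largest $I$ for which $2^Is\leqslant K$. Let $\varphi$ be the maximum of the
resulting functions. Then $\varphi\geqslant(u-l-2s)_+$ near $\partial B_R$, so
$(u-l-2s-\varphi)_+\mathbf{1}_{B_R}$ is an admissible test function. Since
$\varphi$ vanishes outside $B_{R+2Ls}\setminus B_{R-2Ls}$, testing and
\eqref{young} give
$$
D(l+2s,R-2Ls)\leqslant\Lambda\int_{\{u>l\}}g(x,|\nabla u|)|\nabla\varphi|\,dx
\leqslant\gamma\big[D(l,R+2Ls)-D(l,R-2Ls)\big].
$$
Filling the hole, we obtain
$$
D(l+2s,R-2Ls)\leqslant\frac{\gamma}{1+\gamma}\,D(l,R+2Ls).
$$
After $\lfloor s^{-1/2}\rfloor$ applications of this inequality,
$$
D\big(k_j+2\sqrt s,\,R_j-4L\sqrt s\big)\leqslant\exp\big(-s^{-1/2}/\gamma\big).
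$$
The interval $(k_j+2\sqrt s,k_{j+1})$ is high in every $s$-ball $B$ that meets
$B_{R_{j+1}}$. For each of these balls \eqref{measure} yields
$$
|B\cap\{u>k_{j+1}\}|^q\leqslant\gamma s^{-mq}\exp\big(-s^{-1/2}/\gamma\big).
$$
There are at most $\gamma s^{-n}$ of them. As $s\leqslant\rho^4$, inequality
\eqref{induction} follows for $j+1$, under a smallness condition on $\rho$ which
does not depend on $j$.
\end{proof}

\begin{lemma}[lower bound for the energy]\label{llow}
Let $\rho$ be small and $\omega:=\osc_{B_\rho}u\geqslant10\rho$. Let $z$ be the
midpoint between the essential infimum and supremum of $u$ in $B_\rho$. Then, for
both signs,
$$
E\big(u;B_{2L\rho}\cap\{\pm(u-z)>\omega/10\}\big)\geqslant\rho^N/\kappa .
$$
\end{lemma}

\begin{proof}
We may assume $z=0$. By Lemma~\ref{lsup}, applied to $u$ and to $-u$, both sets
$\{u>3\omega/10\}$ and $\{u<-3\omega/10\}$ have capacity
$\capa_{2\rho}(\,\cdot\,;B_{2\rho})$ greater than $\rho^N$. The intervals
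$(\omega/10,3\omega/10)$ and $(-3\omega/10,-\omega/10)$ have length
$\omega/5\in[2\rho,K]$, and each of them separates the values of $u$ on these two
sets. It remains to apply (C) in $B_{2\rho}$ to the two corresponding truncations
of $u$.
\end{proof}

The next lemma is the only place where (${\rm g}_3$) is used.

\begin{lemma}[medians]\label{lmed}
Let $H\geqslant1$, and let $\rho$ be small, depending also on $H$. Let
$\rho^{1/4}\leqslant\delta\leqslant K/H$. For every ball $B$ with
$LB\subset B_{\sqrt\rho}$ there is a number $\mu(B)$ with the following property:
an interval $(k,l)$ of length in $[\delta,H\delta]$ is high in $B$ if $k>\mu(B)$,
and low in $B$ if $l<\mu(B)$.
\end{lemma}

\begin{proof}
Consider only intervals of length in $[\delta,H\delta]$. Let $\mu(B)$ be the
supremum of the left endpoints of those that are not high. It is finite, since
intervals above the range of $u$ are high, while intervals below it are not, by
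\eqref{measure}. We have to exclude the following situation: $(k,l)$ is not high,
$(k',l')$ is not low, and $l'\leqslant k$.

Write $C_h:=\capa_h(B;B)$. If $(k,l)$ is not high, then (C) gives
$$
\capa_{l-k}(\{u\leqslant k\};B)\leqslant\kappa E\big(u;LB\cap\{k<u<l\}\big)
\leqslant\frac{\kappa}{\kappa_1}\,C_{l-k}.
$$
The same bound, with the height $l'-k'$, holds for the set $\{u\geqslant l'\}$.
Thus $B$ is covered by two sets $X_1$, $X_2$ such that
$$
\capa_{h_i}(X_i;B)\leqslant\frac{C_{h_i}}{6c_2^2},\qquad
h_1\geqslant\delta,\quad h_2=\tau h_1,\quad1\leqslant\tau\leqslant H .
$$
Choose $\varepsilon$ with $H^\varepsilon\leqslant2$, and use (${\rm g}_3$) in
$U=LB$; note that $p_U\leqslant q$. Put
$e_0:=c_1H^q\int_{LB}G(x,b_\varepsilon)\,dx$. Splitting the energy of a function
$\varphi$ of height $h_1$ according to whether $|\nabla\varphi|>b_\varepsilon$ or
not, we get
$$
\capa_{h_2}(X_1;B)\leqslant2c_2\tau^{p_U}\capa_{h_1}(X_1;B)+e_0,\qquad
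\tau^{p_U}C_{h_1}\leqslant c_2C_{h_2}+e_0 .
$$
Hence $\capa_{h_2}(X_1;B)\leqslant C_{h_2}/3+2e_0$. By subadditivity,
$C_{h_2}\leqslant C_{h_2}/2+2e_0$, that is, $C_{h_2}\leqslant4e_0$.

If $b_\varepsilon=0$, then $e_0=0$, contrary to \eqref{measure}. Otherwise $w$ and
$1/w$ are bounded. Let $r\leqslant\sqrt\rho$ be the radius of $B$. Then
$e_0\leqslant c'r^n$, while \eqref{scaling} and \eqref{measure} give
$C_{h_2}\geqslant(h_2/r)^pC_r\geqslant c''\rho^{-p/4}r^n$. The positive constants
$c'$, $c''$ do not depend on $\rho$ or $B$, so this is impossible for small $\rho$.
\end{proof}

We now select a scale and a family of levels. It is essential that the constant
$Q$ below does not depend on the number $J$ of levels.

\begin{lemma}[choice of the scale and the levels]\label{lsel}
There are $Q\geqslant1$ and $P_0$, depending only on the data, with the following
property. Let $T\geqslant100$, $J\in\mathbb{N}$ and $P\geqslant\max\{2T^J,P_0\}$.
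Suppose that $\rho$ is small, depending also on $P$, and that
\begin{equation}\label{contrary}
\osc_{B_\rho}u>10K\rho^{1/P}.
\end{equation}
Then there are $r\leqslant\sqrt\rho/L^2$, $z\in\mathbb{R}$, $d\in[\rho^{1/8},K]$
and $d_1,\dots,d_J$ such that, with the notation
$$
a_j:=T^{-j}d,\qquad\delta:=\frac d{8P},\qquad
D^\pm(t,r):=E\big(u;B_r\cap\{\pm(u-z)>t\}\big),
$$
the following hold for both signs:
\begin{gather}
a_j/2\leqslant d-d_j\leqslant2a_j\quad\text{for all }j,\label{sel1}\\
D^\pm(d,r)>0,\qquad D^\pm(d+2a_J,r)\leqslant\tfrac12D^\pm(d,r),\label{sel2}\\
D^\pm(d_j-2\delta,Lr)\leqslant Q\,D^\pm(d_j,r)\quad
\text{for all but at most }J/4\text{ indices }j.\label{sel3}
\end{gather}
\end{lemma}

\begin{proof}
For $z\in\mathbb{R}$ and $t>0$ put
$$
\Phi(z,t,r):=\ln E\big(u;B_r\cap\{u>z+t\}\big)+\ln E\big(u;B_r\cap\{u<z-t\}\big).
$$
Both terms are non-increasing in $t$ and non-decreasing in $r$. They are continuous
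in $(z,t)$, with values in $[-\infty,\infty)$, because $\nabla u=0$ a.e. on each
level set. If $\Phi$ is finite, then $t\leqslant K/2$. Define
\begin{equation}\label{Psi}
\Psi(r):=\sup\bigg\{\Phi(z,d,r)+P\ln\frac dK
+\frac1{32J}\sum_{j=1}^J\Big[\Phi(z,d_j,r)+4P\ln\frac{d_j}K\Big]\bigg\},
\end{equation}
where the supremum is over all $z\in\mathbb{R}$, $d>0$ and
$0<d_j\leqslant d\exp(-T^{-j})$. The function $\Psi$ is non-decreasing.

\emph{The scale.} Let $2L\rho\leqslant r\leqslant\sqrt\rho/L$. By \eqref{cacc} with
a Lipschitz cut-off, $E(u;B_r)\leqslant\gamma\rho^{-q-m}$. So the terms of
\eqref{Psi} containing $\Phi$ add up to at most $N_1\ln(1/\rho)$, where $N_1$
depends only on the data. For a lower bound, take $z$ and $\omega$ from
Lemma~\ref{llow}, $d=\omega/10$ and $d_j=d\exp(-T^{-j})$. By \eqref{contrary},
$P\ln(d/K)\geqslant\ln\rho$. We may assume $P\leqslant\ln(1/\rho)$. After
enlarging $N_1$, still depending only on the data, we get
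\begin{equation}\label{Psibound}
-N_1\ln(1/\rho)\leqslant\Psi(r)\leqslant N_1\ln(1/\rho).
\end{equation}
For small $\rho$, the range of $r$ contains at least $\ln(1/\rho)/(4\ln L)$
consecutive intervals of the form $[r,Lr]$. For one of them,
\begin{equation}\label{good}
\Psi(Lr)\leqslant\Psi(r)+C_0,\qquad C_0:=8N_1\ln L .
\end{equation}
Fix this $r$. By compactness, the supremum $\Psi(r)$ is attained at some point
$(z,d,d_1,\dots,d_J)$. At this point $D^\pm(d,r)>0$ and
$P\ln(d/K)\geqslant-2N_1\ln(1/\rho)$. Thus $d\geqslant\rho^{1/8}$ if we set
$P_0:=16N_1$.

\emph{Proof of \eqref{sel1}.} Multiply $d$ and all the $d_j$ by $e^{-t}$,
$t\geqslant0$. This keeps the constraints, does not decrease any $\Phi$, and lowers
the sum of the remaining terms in \eqref{Psi} by $9Pt/8$. By maximality,
$$
\Phi(z,e^{-t}d,r)-\Phi(z,d,r)\leqslant9Pt/8 .
$$
Write $d_j=e^{-t_j}d$, so that $t_j\geqslant T^{-j}$. Replacing this one $d_j$ by
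$d\exp(-T^{-j})$ and using maximality again, we find
$$
\Phi(z,e^{-t_j}d,r)-\Phi(z,d,r)\geqslant4P\,(t_j-T^{-j}).
$$
The two inequalities give $T^{-j}\leqslant t_j\leqslant2T^{-j}$, and \eqref{sel1}
follows. In particular, $d_j\geqslant d/2$.

\emph{Proof of \eqref{sel2}.} Replace $(z,d,d_j)$ by
$(z+a_J,\,d+a_J,\,d_j-a_J)$. The level $z-d$ stays fixed, and the level $z+d$ rises
by $2a_J$. Each interval $[z-d_j,z+d_j]$ is replaced by a subinterval, so the terms
$\Phi(z,d_j,r)$ do not decrease. With $\eta=T^{-J}$, the terms containing $P$
increase in total by at least
$$
P\ln(1+\eta)+\tfrac18P\ln(1-2\eta)\geqslant P\eta/2\geqslant1 .
$$
By maximality, $\ln D^+(d+2a_J,r)\leqslant\ln D^+(d,r)-1$. For the other sign,
use $z-a_J$.

\emph{Proof of \eqref{sel3}.} Use $(z,e^{-1/P}d,e^{-1/P}d_j)$ as a competitor for
$\Psi(Lr)$. By \eqref{good},
$$
\frac1{32J}\sum_{j=1}^J\big[\Phi(z,e^{-1/P}d_j,Lr)-\Phi(z,d_j,r)\big]\leqslant C_0+2 .
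$$
Each bracket is the sum, over both signs, of the nonnegative numbers
$\ln\big(D^\pm(e^{-1/P}d_j,Lr)/D^\pm(d_j,r)\big)$. At most $J/4$ brackets exceed
$\ln Q:=128(C_0+2)$. Since $e^{-1/P}d_j\leqslant d_j-2\delta$, this proves
\eqref{sel3}.
\end{proof}

Assume from now on that \eqref{contrary} holds, and keep the notation of
Lemma~\ref{lsel}. For small $\rho$ we have $\delta\geqslant\rho^{1/4}$. So
Lemma~\ref{lmed} applies with $H=8P$, and the medians $\mu(B)$ govern all intervals
of length in $[\delta,d]$. Replacing $u$ by $u-z$ or by $z-u$, and transforming the
medians accordingly, we may assume that
\begin{equation}\label{sign}
z=0,\qquad\mu(B_r)\leqslant0 .
\end{equation}
Then $D^+=D$. We call an index $j$ \emph{good} if
$D(d_j-2\delta,Lr)\leqslant Q\,D(d_j,r)$.

\begin{lemma}[two consecutive good levels produce a median]\label{lsink}
There are $T\geqslant100$ and $\sigma\in(0,1/(4L))$, depending only on the data,
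with the following property. If $j$ and $j+1$ are good, then some $\sigma r$-ball
$B$ with $LB\subset B_{2r}$ satisfies
\begin{equation}\label{median}
a_{j+1}/4\leqslant d-\mu(B)\leqslant3a_j .
\end{equation}
\end{lemma}

\begin{proof}
The constants $\gamma$ in this proof do not depend on $T$, $\sigma$, $J$ or $P$.

\emph{Step 1.} We show that for every good index $i$,
\begin{equation}\label{step1}
D(d_i,r)\leqslant\gamma\capa_{a_i}(\{u>d_i\};B_r).
\end{equation}
Let $\varphi$ be admissible for this capacity. Test the equation with
$\min\{(u-d_i)_+,4a_i\}\,\varphi/a_i$. By \eqref{young},
$$
D(d_i,r)-D(d_i+4a_i,r)\leqslant4\Lambda\int_{\{u>d_i\}}g(x,|\nabla u|)|\nabla\varphi|\,dx
\leqslant4\Lambda\varepsilon Q\,D(d_i,r)+\gamma\varepsilon^{1-q}E(\varphi).
$$
By \eqref{sel1}, $d_i+4a_i\geqslant d+2a_J$. Therefore \eqref{sel2} gives
$D(d_i+4a_i,r)\leqslant D(d_i,r)/2$. The choice $\varepsilon=1/(16\Lambda Q)$
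proves \eqref{step1}.

\emph{Step 2.} By \eqref{sel1}, the interval $(d_j,d_{j+1})$ has length in
$[a_j/4,2a_j]\subset[\delta,d]$. By \eqref{sign} it is high in $B_r$. Using
\eqref{scaling}, and then \eqref{step1} with $i=j+1$, we get
$$
\kappa_1D(d_j,Lr)\geqslant\capa_{a_j/4}(\{u>d_{j+1}\};B_r)
\geqslant\gamma^{-1}T^p\,D(d_{j+1},r).
$$
Both indices are good and $L\geqslant2$. Hence
\begin{equation}\label{step2}
D(d_{j+1},2r)\leqslant\gamma\,T^{-p}D(d_j,r).
\end{equation}
So the flux through the level $d_{j+1}$ is much smaller than the flux through the
level $d_j$. We now show that this loss of flux requires a median between, or close
to, these levels.

\emph{Step 3.} Put $s:=\sigma r$ and $\beta:=a_{j+1}/8$, and note that
$\beta\in[\delta,d]$. By \eqref{sel1}, every median in
$[d_j-2\delta,\,d_{j+1}+2\beta]$ satisfies \eqref{median}. Suppose that no $s$-ball
$B$ with $LB\subset B_{2r}$ has its median in this interval.

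The annulus $B_{2r}\setminus B_r$ contains at least $1/(8L\sigma)$ disjoint shells
of the form $Z=B_{R+2Ls}\setminus B_{R-2Ls}$. Since $j$ is good, one of them
satisfies
\begin{equation}\label{shell}
E\big(u;Z\cap\{u>d_j-2\delta\}\big)\leqslant8L\sigma Q\,D(d_j,r).
\end{equation}
Let $\chi$ be the continuous function which vanishes outside
$(d_j,d_{j+1}+\beta)$, equals $t-d_j$ on $[d_j,d_{j+1}]$, and is affine on
$[d_{j+1},d_{j+1}+\beta]$. Then $0\leqslant\chi\leqslant2a_j=16T\beta$ and
$\chi'\geqslant-16T$.

We claim that for each $s$-ball $B$ meeting $\partial B_R$ there is a nonnegative
$\varphi_B\in W^{1,G}_0(LB)$ with
$$
\varphi_B\geqslant\chi(u)\ \text{ a.e. in }B,\qquad
E(\varphi_B)\leqslant\gamma\,T^qE\big(u;LB\cap\{u>d_j-2\delta\}\big).
$$
If $\mu(B)<d_j-2\delta$, we use Lemma~\ref{lcut} with $k=d_j-2\delta$ and the
largest $I$ for which $2^I\delta\leqslant d$. If $\mu(B)>d_{j+1}+2\beta$, the
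interval $(d_{j+1}+\beta,d_{j+1}+2\beta)$ is low in $B$. In this case we multiply
the optimal function for $\capa_\beta(\{u\leqslant d_{j+1}+\beta\};B)$ by $16T$.
This proves the claim.

Let $\varphi:=\max_B\varphi_B$. This function vanishes outside $Z$ and dominates
$\chi(u)$ near $\partial B_R$. By \eqref{shell} and bounded overlap,
$E(\varphi)\leqslant\gamma T^q\sigma D(d_j,r)$. Testing the equation with
$(\chi(u)-\varphi)_+\mathbf{1}_{B_R}$, we obtain
$$
D(d_j,r)-D(d_{j+1},r)\leqslant16T\Lambda\,D(d_{j+1},2r)
+\Lambda\int_{Z\cap\{u>d_j\}}g(x,|\nabla u|)|\nabla\varphi|\,dx .
$$
By \eqref{step2}, \eqref{shell} and \eqref{young} with $\varepsilon=1$, it follows
that
$$
D(d_j,r)\leqslant\gamma\big(T^{1-p}+T^q\sigma\big)D(d_j,r).
$$
Choose first $T$ and then $\sigma$ so that the factor on the right is less than
one. Since $0<D(d_j,r)<\infty$ by \eqref{sel2}, we have a contradiction.
\end{proof}

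We can now finish the proof of Theorem~\ref{th1}. Fix $T$ and $\sigma$ as in
Lemma~\ref{lsink}. The number of $\sigma r$-balls contained in $B_{2r}$ is at most
an integer $S=S(n,\sigma)$. Put
$$
J:=4S+4,\qquad P:=\max\{2T^J,P_0\},\qquad\alpha:=1/P .
$$
These numbers depend only on the data. Suppose that \eqref{holder} fails for a
small $\rho$, so that \eqref{contrary} holds. By \eqref{sel3}, there are at least
$J-1-J/2=2S+1$ indices $j$ for which $j$ and $j+1$ are both good. Each of them
yields a ball satisfying \eqref{median}. Since $3a_{j+2}<a_{j+1}/4$, one ball can
serve at most two indices. Hence $2S+1\leqslant2S$, which is absurd. This proves
\eqref{holder}. Taking $m=1$ and $\rho\leqslant\min\{\rho_0,1/W(\Omega)\}$, or
arguing in the same way for any other $m$, we see that $u$ has a representative in
$C^{0,\alpha}_{\rm loc}(\Omega)$. \qed

\section{Proof of Theorem \ref{th2} (necessity of the capacity condition)}\label{s3}

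Put
$$
L:=2\ell,\qquad c_5:=\max\Big\{1,\frac{2c_4}{1-\theta}\Big\},\qquad
r_*:=\frac1{c_5},\qquad\eta:=\frac{1-\theta}4 .
$$
Let $B=B_r$, $h$ and $f$ be as in condition (C). If $h<c_5r$, we multiply $f$ by
$c_5r/h\in[1,c_5]$. By (${\rm g}_1$) and \eqref{scaling}, this changes both sides of
\eqref{C} by bounded factors. So we may assume $c_5r\leqslant h\leqslant K$.

We minimize $\int_{LB}F(x,\nabla v)\,dx$ over all $v\in W^{1,G}(LB)$ such that
$0\leqslant v\leqslant h$ and $v=f$ a.e. outside $\ell B$. By \eqref{linear} with
large $\varepsilon$ and by (${\rm g}_2$), the gradients of a minimizing sequence are
equi-integrable. A subsequence therefore converges weakly in $W^{1,1}(LB)$. Since
$F$ is convex and nonnegative, the limit $v$ is a minimizer, and
$$
E(v;LB)\leqslant c_3^2\,E(f;LB).
$$
Truncation at the levels $0$ and $h$ does not increase the functional. Hence $v$ is
also a minimizer in $v+W^{1,G}_0(\ell B)$, and property (O) gives
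$$
\osc_Bv\leqslant\theta h+c_4r\leqslant(1-2\eta)h .
$$
Consequently, either $v\leqslant(1-\eta)h$ a.e. in $B$, or $v\geqslant\eta h$ a.e.
in $B$. The function
$$
\varphi:=\min\{h,\,|v-f|/\eta\}\in W^{1,G}_0(LB)
$$
equals $h$ on $B\cap\{f=h\}$ in the first case, and on $B\cap\{f=0\}$ in the
second. By (${\rm g}_1$),
$$
E(\varphi)\leqslant c_1(2/\eta)^q\big(E(v;LB)+E(f;LB)\big)
\leqslant c_1(2/\eta)^q(1+c_3^2)\,E(f;LB).
$$
This proves \eqref{C}, and with it Theorems~\ref{th2} and~\ref{th3}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $u$ is not constant, so that $\omega(R):=\osc_{B_R(0)}u>0$ for large
$R$. The function $u(Rx)/\omega(R)$ solves in $\Omega=B_1(0)$ an equation of the
class \eqref{eq}, \eqref{structure}, with the weight $w(Rx)$ and the same
$\Lambda$. For this weight, (${\rm g}_3$) holds with $c_2=1$, $r_\varepsilon=1$ and
$b_\varepsilon=0$. By Theorem~\ref{th2}, (C) holds with $K=1$ and constants
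independent of $R$. Put $\rho=R^{-1/2}$. By the growth assumption on $W$, there is
a fixed $m$ such that the rescaled weight satisfies $W(\Omega)\leqslant\rho^{-m}$
for all large $R$. Theorem~\ref{th1} now gives
$$
\omega(\sqrt R)\leqslant10\,R^{-\alpha/2}\omega(R).
$$
If $\alpha_0<\alpha/2$, the right-hand side tends to zero as $R\to\infty$, a
contradiction.
\end{proof}

\begin{remark}\label{rem}
Condition (${\rm g}_2$) cannot be dropped from Theorem~\ref{th1}. In
$\Omega=B_1(0)$ take
$$
g(x,t)=w(x)\,t,\qquad w(x)=\exp\Big(-\frac{n-1}{|x|}\Big),\qquad
u(x)=x_1+\frac{x_1}{|x|}.
$$
A direct computation gives ${\rm div}(w\nabla u)=0$ for $x\neq0$. The origin has
zero capacity, so $u$ is a bounded weak solution in $\Omega$, and it is
discontinuous. Conditions (${\rm g}$), (${\rm g}_1$), (${\rm g}_3$) clearly hold.

To check (C), let $B=B_r(x_0)$ and $L=25$. There is a number $\nu$ such that
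$$
\int_{2B}|f-\nu|^2w\,dx\leqslant c(n)\,r^2\int_{LB}|\nabla f|^2w\,dx .
$$
Indeed, if $|x_0|>10r$, then $w$ increases along every segment from $2B$ to the ball
$B_r(x_0+10r\,x_0/|x_0|)$. We take for $\nu$ the mean of $f$ over that ball and
integrate along the segments. If $|x_0|\leqslant10r$, we take for $\nu$ the mean of
$f$ over $\partial B_{12r}(0)$. We then apply the Poincar\'e inequality on spheres
centred at the origin, and integrate the derivative of the spherical mean outwards,
again in the direction in which $w$ increases.

Now let $\zeta$ be a standard cut-off function for the pair $B\subset2B$. If
$\nu\leqslant h/2$, the function $\zeta\,(2f-h)_+$ gives \eqref{C}. Otherwise
$\zeta\,(h-2f)_+$ does.
\end{remark}

\end{document}
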